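\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{theorem}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Aut}{Aut}
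\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\rk}{rk}

\title[The linearity problem for automorphism groups]{Invariant line bundles, Chern numbers, and the linearity problem for automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the automorphism group of a complex projective manifold with a nonzero Chern number is linear. In particular, this holds for every rationally connected variety. For finitely generated groups of automorphisms, it suffices that the Albanese fibers have a nonzero Chern number, and no hypothesis is needed in dimension at most four. We construct the representations from the higher cohomology of invariant line bundles.
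\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Let $X$ be a smooth projective variety over $\C$, and let $\Gamma$ be a subgroup of $\Aut(X)$. Call a group \emph{linear} if it embeds, as an abstract group, in some $\GL_N(\C)$. If $\Gamma$ preserves the isomorphism class of an ample line bundle $L$, then it acts faithfully on the projective space of sections of a power of $L$, and so it is linear. In general there is no such $L$. The group $\Gamma$ still acts linearly on the N\'eron--Severi space $N^1(X)$, and the automorphisms acting trivially there form an algebraic group $G_X$ (see \cite{Fu,Li}). However, an extension of one linear group by another need not be linear. This leads to the following question.

\begin{question}\label{general}
Is every finitely generated subgroup of $\Aut(X)$ linear? For which $X$ is $\Aut(X)$ itself linear?
\end{question}

The two parts of the question are different. If $E$ is an elliptic curve and $n\ge2$, then $\Aut(E^n)$ is not linear. Indeed, in a faithful representation, the Zariski closure of the group of translations by torsion points would be diagonalizable. Its normalizer would act on it through a finite group, whereas $\SL_n(\Z)$ acts faithfully on the torsion points. Projectivity also matters. The automorphism group of the free group $F_3$ acts faithfully on the affine variety $\Hom(F_3,\SL_2)$, and Formanek and Procesi \cite{FP} showed that it is not linear. Cornulier \cite{Co} found nonlinear finitely generated groups of birational transformations of the plane.

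Several consequences of linearity have been established by other means. Bass and Lubotzky \cite{BL} proved that finitely generated subgroups of $\Aut(X)$ are residually finite and virtually torsion-free. Theorems of Tits type were obtained by Zhang \cite{Zh} and Cantat \cite{Ca}, and the Jordan property by Meng and Zhang \cite{MZ}. On the other hand, Lesieutre \cite{Le} showed that $\Aut(X)/\Aut^\circ(X)$ need not be finitely generated. For linearity itself, the difficulty lies in the center of $\Aut^\circ(X)$, which acts trivially both on singular cohomology and on global vector fields.

Our first result says that the positivity of $L$ in the argument above can be dispensed with, provided that we use all of its cohomology.

\begin{theorem}\label{line bundle}
Let $Z$ be a smooth projective variety of dimension $n\ge1$, and let $L$ be a line bundle on $Z$ whose self-intersection number $(L^n)$ is nonzero. Let $\Gamma$ be the group of all $g\in\Aut(Z)$ such that $g^*L\cong L$. Then, for all sufficiently large $m$, the homomorphism
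$$\Gamma\lra\GL(N^1(Z))\times\PGL\big(H^*(Z,L^{\otimes m})\big)$$
is injective.
\end{theorem}

We apply this to the flag bundle of the tangent bundle.

\begin{theorem}\label{chern}
Let $X$ be a smooth projective variety with at least one nonzero Chern number. Then there is an integer $a\ge0$ such that $\Aut(X)$ acts faithfully on
$$H^1(X,\Omega^1_X)\oplus H^*(X,T_X^{\otimes a}).$$
Both $\Aut(X)$ and $\Aut(X)/\Aut^\circ(X)$ are linear.
\end{theorem}

For $n\ge2$, the example of $E^n$ shows that no weaker condition on the Chern numbers will do. Theorem~\ref{chern} covers every $X$ with nonzero topological or holomorphic Euler characteristic. Since the latter is a birational invariant, we obtain the following.

\begin{cor}\label{rc}
Let $X$ be a projective variety, possibly singular, which has a resolution $X'$ with $\chi(X',\cO_{X'})\ne0$. Then $\Aut(X)$ is linear. In particular, the automorphism group of every rationally connected projective variety is linear.
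\end{cor}

For finitely generated groups we can also allow abelian varieties to occur. We agree that a point has the Chern number $1$.

\begin{definition}\label{admissible}
A smooth projective variety $Y$ is \emph{admissible} if it has a connected finite \'etale cover $Y'$ such that the components of a general nonempty fiber of the Albanese map of $Y'$ have a nonzero Chern number.
\end{definition}

\begin{theorem}\label{subvariety}
Let $X$ and $Y$ be smooth projective varieties, and let $\Gamma\subset\Aut(X)$. Suppose that $\Gamma$ acts on $Y$ and that there is an equivariant morphism $Y\lra X$.
\begin{enumerate}
\item[(i)] If $Y$ has a nonzero Chern number, then $\Gamma$ is linear.
\item[(ii)] If $Y$ is admissible and $\Gamma$ is finitely generated, then $\Gamma$ is linear.
\end{enumerate}
\end{theorem}

Here $Y$ may be $X$ itself, or an equivariant resolution of any invariant subvariety. A nonlinear group is therefore constrained along all of its invariant subvarieties. In low dimension these constraints cannot be met.

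\begin{theorem}\label{four}
If $X$ is a projective variety of dimension at most four, then every finitely generated subgroup of $\Aut(X)$ is linear.
\end{theorem}

We do not answer the first part of Question~\ref{general} in full. It remains open when $\dim X\ge5$ and no $Y$ as in Theorem~\ref{subvariety} exists.

The idea of the proof of Theorem~\ref{line bundle} is as follows. The space $V=H^*(Z,L^{\otimes m})$ has dimension of order $m^n$, while multiplication by a nonzero section of a fixed line bundle has kernel and cokernel of dimension $O(m^{n-1})$. Thus the function field of $Z$ acts on $V$ up to errors of small rank, and its nonzero elements act almost invertibly. An automorphism that is a scalar on $V$ commutes with these operators, so it fixes every rational function. This is an algebraic counterpart of Andersen's use of Toeplitz operators to prove the asymptotic faithfulness of quantum representations \cite{An}. The cohomological estimates are of the kind used by de Fernex, K\"uronya, and Lazarsfeld \cite{dFKL}. For Theorem~\ref{subvariety}(ii), we apply the same argument along the Albanese fibers, and we study the resulting sheaves with Mukai's Fourier transform \cite{Mu}.

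The paper is organized as follows. Section~\ref{chern numbers} contains the proofs of Theorems~\ref{line bundle}, \ref{chern}, and \ref{subvariety}(i), and of Corollary~\ref{rc}. Section~\ref{albanese} contains those of Theorems~\ref{subvariety}(ii) and \ref{four}.

\begin{notation}
Varieties are irreducible and defined over $\C$, and representations are complex and finite-dimensional. We write $H^*=\bigoplus_iH^i$ and $h^*=\dim H^*$. The identity component of an algebraic group $K$ is $K^\circ$. If $\cJ$ is a vector bundle on $Y$, then $\Aut(Y,\cJ)$ is the group of automorphisms of $Y$ together with a lift to $\cJ$. It acts faithfully on $\bP(\cJ\oplus\cO_Y)$. For a coherent sheaf $\cG$, we write $\cP^k(\cG)$ for its sheaf of principal parts of order $k$, whose fiber at $x$ is $\cG_x/\mathfrak m_x^{k+1}\cG_x$.

If a group $\Gamma$ acts on a variety, a nonempty closed subset is \emph{periodic} if it is preserved by a subgroup of finite index. The irreducible components of a periodic set are periodic.

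We will use two standard facts. First, a group with a linear subgroup of finite index is linear. Second, if $\Omega$ is a closed subgroup of a linear algebraic group, with normalizer $N(\Omega)$, then $N(\Omega)/\Omega$ is a linear algebraic group.
\end{notation}

\section{Nonzero Chern numbers}
\label{chern numbers}

We begin with a uniform version of a familiar estimate (compare \cite{dFKL}).

\begin{lemma}\label{growth}
Let $L$ be a line bundle on a projective variety $Z$, let $S$ be a scheme of finite type, and let $\cG$ be a coherent sheaf on $Z\times S$ whose fibers $\cG_s$ have supports of dimension at most $e$. Then there is a constant $c$ such that $h^*(\cG_s\otimes L^{\otimes m})\le c\,m^e$ for all $s\in S(\C)$ and all $m\ge1$.
\end{lemma}

\begin{proof}
We use induction on $e$. By noetherian induction, we may assume that $S$ is integral and replace it by a nonempty open subset. So we may assume that $\cG$ is flat over $S$. If $e=0$, then $\cG_s$ has constant finite length, and we are done.

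Let $e\ge1$, and write $L=A_1\otimes A_2^{-1}$ with $A_1,A_2$ very ample. Fix $s_0\in S(\C)$, and choose sections $a_i$ of $A_i$ which do not vanish at any associated point of $\cG_{s_0}$. By flatness and properness, after shrinking $S$ around $s_0$, the maps $a_i:\cG\otimes A_i^{-1}\lra\cG$ are injective on every fiber. The fibers of their cokernels $\cG^{(i)}$ have supports of dimension at most $e-1$. Since $L^{\otimes(m+1)}\otimes A_1^{-1}=L^{\otimes m}\otimes A_2^{-1}$, the long exact sequences give
$$h^*(\cG_s\otimes L^{\otimes(m+1)})-h^*(\cG_s\otimes L^{\otimes m})\le h^*(\cG^{(1)}_s\otimes L^{\otimes(m+1)})+h^*(\cG^{(2)}_s\otimes L^{\otimes m}).$$
The right side is $O(m^{e-1})$ uniformly in $s$, and $h^*(\cG_s\otimes L)$ is bounded by semicontinuity. Summing over $m$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{line bundle}]
Fix a very ample line bundle $A$ and a nonzero section $s$ of $A$, with divisor $D_s$. Put $V=H^*(Z,L^{\otimes m})$. An isomorphism $g^*L\cong L$ is unique up to a scalar, so $\Gamma$ acts projectively on $V$. Suppose that $g\ne1$ acts trivially on $N^1(Z)$ and by a scalar on $V$. We will bound $m$ independently of $g$.

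The ratios $t/s$, with $t\in H^0(Z,A)$, generate the function field of $Z$. Hence we may choose $t$ so that
$$u:=t\otimes g^*s-s\otimes g^*t\in H^0(Z,A\otimes g^*A)$$
is nonzero. Let $D_u$ be its divisor. Both $s$ and $t$ give maps from $V$ to $H^*(Z,L^{\otimes m}\otimes A)$, and we let
$$V'=\{v\in V: tv\in sV\}.$$
The space $V/V'$ embeds in the cokernel of $s$, so
$$\dim V/V'\le h^*(D_s,L^{\otimes m}\otimes A).$$

Let $v\in V'$, say $tv=sw$. Pull this equation back by $g$. Since $g$ multiplies $v$ and $w$ by the same nonzero scalar, we get $(g^*t)v=(g^*s)w$ in $H^*(Z,L^{\otimes m}\otimes g^*A)$. Therefore
$$uv=(g^*s)\,tv-s\,(g^*t)v=(g^*s)\,sw-s\,(g^*s)w=0.$$
Thus $V'$ lies in the kernel of multiplication by $u$, which is a quotient of $H^*(D_u,L^{\otimes m}(D_u))$. We obtain
$$\dim V\le h^*(D_s,L^{\otimes m}\otimes A)+h^*(D_u,L^{\otimes m}(D_u)).$$

The divisor $D_u$ is numerically equivalent to $2A$. Effective divisors in this numerical class have a fixed Hilbert polynomial, so they form a family of finite type. By Lemma~\ref{growth}, we have $\dim V\le c\,m^{n-1}$, with $c$ independent of $g$ and $m$. On the other hand, the Riemann--Roch theorem gives
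$$\dim V\ge|\chi(Z,L^{\otimes m})|=\frac{|(L^n)|}{n!}\,m^n+O(m^{n-1}).$$
This bounds $m$, as required.
\end{proof}

For a vector bundle $\cE$ of rank $r$ on $Y$, let $\Fl(\cE)$ be the bundle of complete flags of quotients $\cE=\cQ_r\to\dots\to\cQ_0=0$, and let $L_i$ be the kernel of $\cQ_i\to\cQ_{i-1}$.

\begin{lemma}\label{flag}
Let $\cE$ and $\cJ$ be vector bundles on a smooth projective variety $Y$, and suppose that $\cE$ has a nonzero Chern number. Put
$$Z=\Fl(\cE)\times_Y\bP(\cJ\oplus\cO_Y).$$
Then there are integers $\lambda_1\ge\dots\ge\lambda_r\ge0$ and $b$ such that
$$L=L_1^{\otimes\lambda_1}\otimes\dots\otimes L_r^{\otimes\lambda_r}\otimes\cO(b)$$
satisfies $(L^{\dim Z})\ne0$.
\end{lemma}

\begin{proof}
Let $x_i=c_1(L_i)$ and $\xi=c_1(\cO(1))$. The monomial
$$\mu=x_1^{r-1}x_2^{r-2}\cdots x_{r-1}\,\xi^{\rk\cJ}$$
has degree one on the fibers of $Z\to Y$. The Chern classes of $\cE$ pull back to the elementary symmetric functions of the $x_i$. By hypothesis and the projection formula, there is a homogeneous polynomial $P$ of degree $\dim Y$ with $\int_ZP(x_1,\dots,x_r)\mu\ne0$. Hence some monomial in the $x_i$ and $\xi$ has nonzero integral. It follows that $\int_Z(\sum\lambda_ix_i+b\xi)^{\dim Z}$ is a nonzero polynomial in $(\lambda,b)$. The tuples allowed in the statement are Zariski dense.
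\end{proof}

\begin{proof}[Proof of Theorem~\ref{chern}]
We may assume $\dim X\ge1$. Apply Lemma~\ref{flag} with $\cE=T_X$ and $\cJ=0$. The group $\Aut(X)$ acts faithfully on $Z=\Fl(T_X)$, and it acts on each $L_i$. By the Borel--Weil--Bott theorem,
$$H^*(Z,L^{\otimes m})=H^*(X,S^{m\lambda}T_X),$$
where $S^{m\lambda}$ is the Schur functor. This is an equivariant direct summand of $H^*(X,T_X^{\otimes a})$, where $a=m\sum\lambda_i$.

An automorphism which is trivial on $H^1(X,\Omega_X^1)$ is trivial on $N^1(X)$. It is then trivial on $N^1(Z)$, which is spanned by $N^1(X)$ and the $L_i$. The first assertion now follows from Theorem~\ref{line bundle}, on taking $m$ large. The representation is algebraic on $\Aut^\circ(X)$, so the image of this normal subgroup is closed. Hence $\Aut(X)/\Aut^\circ(X)$ is linear as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rc}]
We may take $X'$ to be a functorial resolution \cite{Ko2}, so that $\Aut(X)\subset\Aut(X')$. The number $\chi(\cO_{X'})$ is a linear combination of Chern numbers, so Theorem~\ref{chern} applies. If $X'$ is rationally connected, then $\chi(\cO_{X'})=1$ by \cite[IV.3.8]{Ko}.
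\end{proof}

To treat invariant subvarieties, we replace the action on $X$ by a linear action on jets.

\begin{lemma}\label{jets}
Let $\Gamma\subset\Aut(X)$, and let $\nu:Y\lra X$ be an equivariant morphism of smooth projective varieties. Put $\cJ=\nu^*\cP^k(\cO_X)$. If $k$ is large, then
$$\Gamma\lra\GL(N^1(X))\times\Aut(Y,\cJ)$$
is injective.
\end{lemma}

\begin{proof}
Fix $x\in\nu(Y)$. The kernel is contained in the group of elements of $G_X$ which fix $x$ and act trivially on $\cO_{X,x}/\mathfrak m_x^{k+1}$. These are closed subgroups of the algebraic group $G_X$. They decrease with $k$ and have trivial intersection, so they are eventually trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{subvariety}(i)]
Choose $\cJ$ as in Lemma~\ref{jets}, and apply Lemma~\ref{flag} with $\cE=T_Y$. The group $\Aut(Y,\cJ)$ acts faithfully on $Z$ and preserves $L$. It is therefore linear by Theorem~\ref{line bundle}, and so is $\Gamma$.
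\end{proof}

\section{Albanese fibrations}
\label{albanese}

We need three lemmas. The first will detect elements of a torus, and the other two will detect unipotent elements.

Recall the Deligne pairing on a smooth projective variety $F$ of dimension $d$ (see \cite{De2,El,Du}). It assigns to line bundles $M_0,\dots,M_d$ a complex line $\langle M_0,\dots,M_d\rangle$. It is a multi-additive functor of Picard categories, compatible with automorphisms of $F$. Multiplication by $c\in\C^*$ on $M_i$ induces multiplication by $c^{e_i}$, where $e_i$ is the intersection number of the other $d$ bundles.

\begin{lemma}\label{torus}
Let $N$ be a line bundle on a smooth projective variety $F$, and let $\Gamma\subset\Aut(F,N)$ be finitely generated. Then $\Gamma$ has a representation whose kernel meets the scalars $\C^*\subset\Aut(F,N)$ only in roots of unity.
\end{lemma}

\begin{proof}
Choose a finitely generated subgroup $\Lambda_1\subset\Pic(F)$ which contains $N$ and surjects onto the N\'eron--Severi group. There is a finitely generated $\End(\Pic^0F)$-submodule $M\subset\Pic^0(F)$ such that the generators of $\Gamma$ and their inverses map $\Lambda_1$ into $\Lambda=\Lambda_1+M$. Then $\Lambda$ is a finitely generated $\Gamma$-stable group. Replacing $\Lambda$ by a multiple and $N$ by a power, we may assume that $\Lambda$ is free. If $N$ is now trivial, the action on $H^0(F,N)$ suffices. So assume that it is not.

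Using a basis of $\Lambda$, form a graded $\cO_F$-algebra $\bigoplus_{a\in\Lambda}M_a$, where $M_a$ is a line bundle of class $a$, and identify $N$ with the corresponding summand. Every element of $\Gamma$ lifts to an automorphism of this algebra which permutes the summands and induces the given map on $N$. Let $\widehat\Gamma$ be generated by lifts of the generators of $\Gamma$. Its elements over the identity of $F$ are given by characters $t\in\Hom(\Lambda,\C^*)$. The kernel $\Delta$ of $\widehat\Gamma\to\Gamma$ consists of those with $t(N)=1$.

Since $\Lambda$ is free and the pairing is multi-additive, the nonzero vectors of the lines $\langle M_{a_0},\dots,M_{a_d}\rangle$ generate an extension of abelian groups
$$0\lra\C^*\lra\cD\lra\Lambda^{\otimes(d+1)}\lra0.$$
The group $\widehat\Gamma$ acts on $\cD$, trivially on $\C^*$. Writing $\C^*$ additively, a character $t$ acts as $1+\iota(t)$, where
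$$\iota(t)(a_0\otimes\dots\otimes a_d)=\sum_{i=0}^d(a_0\cdots\widehat{a_i}\cdots a_d)\,t(a_i).$$
This formula defines a $\C$-linear map $\iota$ on $\Hom(\Lambda,\C^*\otimes_\Z\C)$. It is injective, because $\iota(t)(a^{\otimes(d+1)})=(d+1)(a^d)\,t(a)$ and the ample classes generate $\Lambda$.

Lifts of a basis of $\Lambda^{\otimes(d+1)}$, together with finitely many elements of $\C^*$, generate a $\widehat\Gamma$-stable subgroup $\cD_0\subset\cD$. Let $\Omega$ be the Zariski closure of the image of $\Delta$ in $\GL(\cD_0\otimes\C)$. Every element of $\Omega$ has the form $1+\iota(t')$, with $t'$ in the $\C$-span of $\Delta$; in particular $t'(N)=0$. We get a homomorphism $\Gamma\to N(\Omega)/\Omega$. A scalar $c\in\Gamma$ lifts to a character $t$ with $t(N)=c$. If $c$ is in the kernel, the injectivity of $\iota$ gives $c\otimes1=0$ in $\C^*\otimes_\Z\C$. So $c$ is a root of unity.
\end{proof}

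Let $A$ be an abelian variety. Its automorphisms, as a variety, have the form $x\mapsto g(x)+b$ with $g\in\End(A)^*$. A finitely generated group of them lies in $M\rtimes\End(A)^*$ for some finitely generated $\End(A)$-submodule $M\subset A(\C)$. Such a group is linear, since it acts faithfully on the finitely generated abelian group $M\oplus\Z\oplus H_1(A,\Z)$. A vector bundle on $A$ is \emph{unipotent} if it is an iterated extension of copies of $\cO_A$.

\begin{lemma}\label{unipotent}
Let a group $\Delta$ act on $(A,\cF)$, where $\cF$ is unipotent, and suppose that its image in $\Aut(A)$ is finitely generated. Then $\Delta$ has a representation $\rho$ with the following property: an element acting trivially on $A$ lies in $\ker\rho$ if and only if it acts trivially on $\cF$.
\end{lemma}

\begin{proof}
Let $p:A^\natural\to A$ be the universal vector extension, and let $\Theta$ be its kernel, a vector group. Endomorphisms of $A$ lift uniquely to $A^\natural$. We have $H^0(A^\natural,\cO)=\C$ and $H^1(A^\natural,\cO)=0$ by \cite[2.4.1]{La}. Hence $p^*\cF$ is the trivial bundle with fiber $V_1=H^0(A^\natural,p^*\cF)$.

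Let $\widetilde\Delta$ be the group of pairs consisting of an element of $\Delta$ and a lift of its action on $A$ to an element of $A^\natural(\C)\rtimes\End(A)^*$. This is an extension of $\Delta$ by $\Theta$, and it acts on $V_1$. The translation parts of its elements lie in $M^\natural=p^{-1}(M)$, with $M$ as above. Let $V_2$ be the pushout of
$$\Theta\longleftarrow\Theta\otimes_\Z\C\lra M^\natural\otimes_\Z\C.$$
It is an extension of $M\otimes\C$ by $\Theta$, so it has finite dimension. The group $\widetilde\Delta$ acts on $V_2$ by affine maps, and $\Theta$ acts faithfully by translations.

The homomorphism $\widetilde\Delta\to\GL(V_1)\times\Aff(V_2)$ is algebraic on $\Theta$, so it maps $\Theta$ onto a closed subgroup $\Omega$. Let $\rho:\Delta\to N(\Omega)/\Omega$ be the induced map. If $\delta$ acts trivially on $A$, then its lift $(\delta,\mathrm{id})$ acts trivially on $V_2$. This lift maps into $\Omega$ exactly when it also acts trivially on $V_1$, that is, when $\delta$ acts trivially on $\cF$.
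\end{proof}

\begin{lemma}\label{splitting}
Let a group $\Delta$ act on $(A,\cF)$, where $\cF$ is a vector bundle, and suppose that $A$ has no proper periodic subset. Then there is a $\Delta$-stable decomposition $\cF=\cF_u\oplus\cF'$, with $\cF_u$ unipotent and $H^*(A,\cF')=0$.
\end{lemma}

\begin{proof}
Let $\Phi:D^b(A)\to D^b(\widehat A)$ be Mukai's equivalence \cite{Mu}. For $a\in A$, let $t_a$ be the translation by $a$, and let $P_a$ be the corresponding line bundle on $\widehat A$. Recall that $\Phi(t_a^*\cF)\cong\Phi(\cF)\otimes P_{-a}$, and that $\Phi\circ g^*\cong\widehat g_*\circ\Phi$ for $g\in\End(A)^*$. If $\delta\in\Delta$ has linear part $g$, then $g^*t_{\delta(a)}^*\cF\cong t_a^*\cF$. So every cohomology sheaf $\cH$ of $\Phi(\cF)$ satisfies
\begin{equation}\label{twist}
\cH\otimes P_{-\delta(a)}\cong\widehat g^{\,*}(\cH\otimes P_{-a})\qquad(a\in A).
\end{equation}
In particular, the maps $\widehat g$ preserve the support of $\Phi(\cF)$.

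We claim that no positive-dimensional component $S$ of this support contains $0$. Suppose that one does. Passing to a subgroup of finite index, we may assume that $S$ is invariant. Let $B$ be the identity component of the group of translations preserving $S$, and choose $\cH$ whose support contains $S$.

Suppose first that $B\ne0$. Then $B\subset S$, and $B$ is invariant. Put
$$\theta(a)=\det\big((\cH\otimes P_{-a})|_B\big)=\theta(0)\otimes P_{-a}^{\otimes r}|_B,$$
where $r>0$ is the rank of $\cH|_B$. Since $A\to\Pic^0(B)$ is surjective, the set of $a$ for which $\theta(a)$ is a symmetric line bundle is closed, nonempty, and proper. It is invariant by \eqref{twist}, which is a contradiction.

Suppose next that $B=0$. Then $S$ is of general type, so its automorphism group is finite \cite[10.9, 14.3]{Ue}. We may thus assume that the maps $\widehat g$ are the identity on $S$. Let $\nu:S'\to S$ be a resolution, and put $\theta(a)=\det\nu^*(\cH\otimes P_{-a})$. The morphism $\theta:A\to\Pic(S')$ is nonconstant, because $S'\to\widehat A$ is nonconstant. Its fibers are invariant by \eqref{twist}, which is again a contradiction. This proves the claim.

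It follows that $\Phi(\cF)$ is, in a unique way, the direct sum of a complex supported at $0$ and a complex supported away from $0$. Let $\cF=\cF_u\oplus\cF'$ be the corresponding decomposition. By uniqueness it is stable under all of $\Aut(A,\cF)$. The derived fiber of $\Phi(\cF')$ at $0$ computes $H^*(A,\cF')$, which therefore vanishes. Up to a fixed shift, $\Phi^{-1}$ takes coherent sheaves supported at $0$ to unipotent bundles. Hence the vector bundle $\cF_u$ is unipotent.
\end{proof}

Now let $X$ be a smooth projective variety, and let $\Gamma\subset\Aut(X)$ be finitely generated. Let $\Gamma_0$ be the subgroup acting trivially on $N^1(X)$, on $H^0(X,T_X)$, and on $\Alb(X)$. Then $\Gamma/\Gamma_0$ is linear. Let $K$ be the Zariski closure of $\Gamma_0$ in $G_X$.

The group $K^\circ$ acts trivially on the Lie algebra of $\Aut^\circ(X)$, so it is central in $\Aut^\circ(X)$. It is affine, because the kernel of $\Aut^\circ(X)\to\Alb(X)$ is affine \cite{Fu,Li}. Thus
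$$K^\circ=U\times T,$$
where $U$ is a vector group and $T$ is a torus. Both are normalized by $\Gamma$.

\begin{proposition}\label{criterion}
Suppose that there is a $\Gamma K^\circ$-equivariant coherent sheaf $\cG$ on $\Alb(X)$ on which $K^\circ$ acts algebraically and $U$ acts faithfully. Then $\Gamma$ is linear. In particular, $\Gamma$ is linear if $U$ is trivial.
\end{proposition}

\begin{proof}
Consider pairs $(\Gamma',\rho)$, where $\Gamma'$ has finite index in $\Gamma$ and $\rho$ is a representation of $\Gamma'K^\circ$ such that $K^\circ\cap\ker\rho$ is Zariski closed. Choose a pair for which this kernel has the least dimension, and put $W=U\cap\ker\rho$. We first show that $W$ is trivial.

Suppose not. The support of $\sum_{w\in W}(w-1)\cG$ is then nonempty and $\Gamma'$-invariant. Let $A$ be an irreducible periodic subset of it of least dimension. We claim that $A$ is a translate of an abelian subvariety. Indeed, let $B$ be the identity component of the group of translations preserving $A$. The quotient $A/B$ is a point or is of general type, so the fibers of $A\to A/B$ are periodic. By minimality, $A$ is one such fiber.

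Shrink $\Gamma'$ so that it preserves $A$. Since $A$ has no proper periodic subset, every $\Gamma'$-equivariant coherent sheaf on $A$ is locally free. By Krull's intersection theorem, $W$ acts nontrivially on $\cE=\cP^k(\cG)|_A$ when $k$ is large. Put
$$\cI=\sum_{w\in W}(w-1)\cE,\qquad\cQ=\cI^W,\qquad\cF=\cE\otimes\cQ^\vee.$$
These are $\Gamma'K^\circ$-equivariant vector bundles. We have $\cQ\ne0$, because the operators $w-1$ commute and are nilpotent. Therefore
$$\sum_{w\in W}(w-1)\cF=\cI\otimes\cQ^\vee$$
has a nonzero global section, namely the inclusion of $\cQ$ in $\cI$.

Write $\cF=\cF_u\oplus\cF'$ as in Lemma~\ref{splitting}. If $W$ acted trivially on $\cF_u$, this section would lie in $\cF'$, which has no sections. So $W$ acts nontrivially on $\cF_u$. Lemma~\ref{unipotent} gives a representation of $\Gamma'K^\circ$ whose kernel on $K^\circ$ is the kernel of the action on $\cF_u$. That kernel is closed and does not contain the connected group $W$. Adding this representation to $\rho$ contradicts our choice.

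Thus $W$ is trivial. A closed subgroup of $U\times T$ is the product of its unipotent and semisimple parts, so $K^\circ\cap\ker\rho\subset T$.

Next, let $F$ be a component of the fixed locus of $T$ in $X$; this locus is smooth and nonempty. Decompose the normal bundle of $F$ into weight bundles $N_\chi$. As $T$ acts faithfully on $X$, the characters $\chi$ which occur have trivial common kernel. The group $\Gamma$ permutes the finitely many pairs $(F,\chi)$, so we may assume that $\Gamma'$ preserves $F$ and each $N_\chi$. An element $t\in T$ acts on $\det N_\chi$ by the scalar $\chi(t)^{\rk N_\chi}$. Applying Lemma~\ref{torus} to each $\det N_\chi$, we get a representation $\rho'$ of $\Gamma'$ such that $T\cap\ker\rho'$ is a torsion group.

Consider the sum of $\rho$, $\rho'$, and a faithful representation of $\Gamma/\Gamma_0$. Its kernel on $\Gamma'$ lies in $K$ and meets $K^\circ$ in a torsion group, so it is a torsion group. By \cite{BL}, a finitely generated group of automorphisms of a complex variety has a torsion-free subgroup of finite index. Hence our representation is faithful on a subgroup of finite index in $\Gamma$.
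\end{proof}

\begin{proof}[Proof of Theorem~\ref{subvariety}(ii)]
By Lemma~\ref{jets}, we may assume that $\Gamma\subset\Aut(Y,\cJ)$ for a nonzero vector bundle $\cJ$. Let $Y'$ be as in Definition~\ref{admissible}. Since $Y$ has only finitely many \'etale covers of each degree, a subgroup of finite index in $\Gamma$ lifts to $Y'$. It is the quotient of the finitely generated group of its lifts by a finite normal subgroup. Such a quotient of a linear group is linear, so we may assume that $Y'=Y$.

Now take $X=\bP(\cJ\oplus\cO_Y)$, so that $\Gamma\subset\Aut(X)$ and $\Alb(X)=\Alb(Y)$. Define $K$ and $U$ as above. The group $K$ acts trivially on $N^1(X)$, so it preserves the fibration $X\to Y$. Like $\Gamma$, it also preserves the zero section and the divisor at infinity. Hence $K\subset\Aut(Y,\cJ)$, and $\Gamma K^\circ$ acts faithfully on
$$Z=\Fl(T_Y)\times_YX.$$
Let $\pi:Z\to\Alb(Y)$ be the natural map.

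On a component of a general Albanese fiber of $Y$, the bundle $T_Y$ is an extension of a trivial bundle by the tangent bundle of that component. So it has a nonzero Chern number there. Lemma~\ref{flag} gives a line bundle $L$ on $Z$, a product of tautological bundles, with nonzero top self-intersection on the components of a general fiber of $\pi$. The sheaves
$$\cG_m=\bigoplus_iR^i\pi_*L^{\otimes m}$$
are $\Gamma K^\circ$-equivariant, and $K^\circ$ acts on them algebraically.

Let $u\in U$ be nontrivial. Choose a point $z\in Z$ moved by $u$, such that the fiber of $\pi$ through $z$ is smooth, is general in the above sense, and satisfies cohomology and base change for every $m$. This excludes only countably many proper closed subsets. Being connected, $U$ preserves the component $Z_0$ of the fiber containing $z$ and acts trivially on $N^1(Z_0)$. By Theorem~\ref{line bundle}, $u$ acts nontrivially on $H^*(Z_0,L^{\otimes m})$ for large $m$, and hence on $\cG_m$.

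The kernels of the actions of $U$ on the $\cG_m$ are therefore closed subgroups with trivial intersection. So $U$ acts faithfully on a finite direct sum of these sheaves, and Proposition~\ref{criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{four}]
By functorial resolution we may assume that $X$ is smooth. Suppose that $\Gamma\subset\Aut(X)$ is finitely generated and not linear. By Proposition~\ref{criterion}, the group $U$ is nontrivial.

\begin{claim}\label{cy}
Every proper irreducible periodic subset $Y\subset X$ is a smooth threefold without proper periodic subsets. It has a finite \'etale cover $\widetilde Y$ with trivial canonical bundle and $h^{1,0}(\widetilde Y)=h^{2,0}(\widetilde Y)=0$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cy}]
Since $\dim Y\le3$, it is enough to treat the case where $Y$ has no proper periodic subset. Then $Y$ is smooth. By Theorem~\ref{subvariety}(ii), it is not admissible.

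Suppose that $Y$ is not uniruled. Then it has a nonzero pluricanonical form (for threefolds, see \cite{Mi,Mo}). Automorphisms act on the pluricanonical forms of each degree through a finite group \cite[14.10]{Ue}. So the zero set of this form is preserved by a subgroup of finite index, and it must be empty. Thus the canonical bundle is torsion. By the Beauville--Bogomolov theorem \cite{Be}, a finite \'etale cover of $Y$ is an abelian variety, a K3 surface, the product of a K3 surface and an elliptic curve, or a threefold as in the claim. In the first three cases $Y$ would be admissible.

Suppose that $Y$ is uniruled. The base $R$ of its maximal rationally connected fibration has dimension at most two and is not uniruled \cite{Ko,GHS}. Choose $R$ smooth and minimal, so that its birational transformations are automorphisms. The indeterminacy locus of $Y\dashrightarrow R$ is then invariant, hence empty. So $R$ has no proper periodic subset. By the preceding argument, it has a finite \'etale cover $R'$ which is an abelian variety (possibly a point) or a K3 surface. Put $Y'=Y\times_RR'$. In the first case, the general Albanese fiber of $Y'$ is rationally connected. In the second, $\Alb(Y')=0$ and $\chi(\cO_{Y'})=\chi(\cO_{R'})=2$. Either way $Y$ is admissible, which is a contradiction.
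\end{proof}

Let $r\ge1$ be the dimension of a general $U$-orbit, and let $D$ be the set of points whose orbits have smaller dimension. It is closed, proper, and $\Gamma$-invariant, and it is nonempty by Borel's fixed point theorem. By the claim, $\dim X=4$, and $X$ has no periodic subset of codimension two or more.

Send a general point of $X$ to the closure of its $U$-orbit in the Chow variety, and let $W$ be the normalization of the closure of the image. The resulting map $q:X\dashrightarrow W$ is $\Gamma$-equivariant. Its indeterminacy locus is invariant and has codimension at least two, so $q$ is a morphism. A general fiber $F$ is a smooth compactification of an orbit $\bA^r$, with boundary $D\cap F$. Let $Y$ be a component of $D$ which dominates $W$.

Suppose that $r\ge2$. Every boundary divisor of $F$ is either birational to the hyperplane at infinity of $\bP^r$ or exceptional over $\bP^r$. In both cases it is ruled \cite[VI.1.2]{Ko}. Then $Y$ is uniruled, contrary to the claim. Hence $r=1$, and $Y\to W$ is birational. Its exceptional locus must be empty, since $Y$ has no proper periodic subset. So $Y\cong W$. For the same reason, $q$ has no critical values.

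Thus $X\to Y$ is a $\bP^1$-bundle with a section. The complement of the section is a torsor under a line bundle $N$ on $Y$. The group $U$ acts on its fibers by translations, which identifies $U$ with a nonzero linear subspace of $H^0(Y,N)$. Passing to a subgroup of finite index, we may assume that $\Gamma$ preserves all these data. The linear system $U$ has invariant base locus, so it is base point free. It defines an equivariant morphism $\varphi$ from $Y$ onto a subvariety $B$ of a projective space.

We show that $B$ is a point. It has no proper periodic subset, so it is a closed orbit of the identity component of the Zariski closure of the image of $\Gamma$ in the projective linear group. Hence $B$ is a rational homogeneous variety, and it is simply connected. The map $\varphi$ has no critical values, so $\widetilde Y\to B$ is smooth, with connected fibers. These have trivial canonical bundle; let $k$ be their dimension. The monodromy is trivial. By the global invariant cycle theorem \cite[4.1.1]{De1}, a holomorphic volume form on a fiber is therefore the restriction of a holomorphic $k$-form on $\widetilde Y$. So $k$ is $0$ or $3$. If $k=0$, then $\widetilde Y\cong B$ would be rational. Thus $k=3$, and $B$ is a point.

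It follows that $N$ is trivial. Since $H^1(Y,\cO_Y)=0$, the torsor is trivial too, and $X\cong Y\times\bP^1$. The variety $Y$ has no nonzero vector fields, because $T_{\widetilde Y}\cong\Omega^2_{\widetilde Y}$. So $\Aut^\circ(X)=\PGL_2(\C)$. This group has trivial center, whereas $U$ is a nontrivial central subgroup. This contradiction proves Theorem~\ref{four}.
\end{proof}

The proof shows where the remaining difficulty in Question~\ref{general} first appears. In dimension five, a minimal periodic subvariety could be a Calabi--Yau threefold of codimension two with Euler characteristic zero. All its Chern numbers vanish, so the Riemann--Roch theorem gives no lower bound for the cohomology of its tensor bundles. We do not know how to detect the group $U$ in that case.

\end{document}
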